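\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\newcommand{\done}{\hfill$\Box$\medskip}
\title{A Smooth Toroidal Compactification of Least Volume\\
       from a Threefold with Ten Nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section*{Introduction}
All varieties are complex, and a {\em node} is an ordinary double point.
Surfaces with many nodes, such as the octic of Endra\ss\ \cite{endrass}, are
measured against the bound of Miyaoka \cite{miyaoka}. That bound is a form of
the Miyaoka--Yau inequality, in which equality holds for quotients of the ball.
This note shows that in dimension three a nodal hypersurface does reach
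equality, and that it produces the smallest ball quotient of its kind.

Let $\Gamma$ be a torsion free, non--uniform lattice acting on the ball
$\Ball^n$, with unipotent parabolic elements. Closing each cusp of
$\Ball^n/\Gamma$ by an abelian variety gives a projective manifold $Y$ with a
smooth boundary divisor $D$. The pair $(Y,D)$ is called a {\em smooth toroidal
compactification}. Its {\em volume} is that of $\Ball^n/\Gamma$, for
holomorphic sectional curvature $-1$.

\begin{theorem}
There is a theta divisor $X$ in an abelian fourfold which has ten nodes and no
other singularities, and which contains ten abelian surfaces. On a suitable
projective small resolution $Y$ of $X$ these surfaces become disjoint. Let $D$
be their union.
\begin{itemize}
\item[(i)] $(Y,D)$ is a smooth toroidal compactification, with ten cusps,
   Euler number $-4$ and volume $32\pi^3/3$.
\item[(ii)] $K_Y$ is not ample, the canonical model of $Y$ is $X$, and
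   $\pi_1(Y)=\Z^8$.
\item[(iii)] The volumes of smooth toroidal compactifications of dimension
   three are exactly the numbers
   \[
       \frac{32\pi^3}{3}\,k,\qquad k=1,2,3,\ldots
   \]
   Each of them is attained by an example whose canonical divisor is not ample.
\end{itemize}
\end{theorem}

In dimension two the least volume is attained by Hirzebruch's blown up abelian
surface \cite{hirzebruch}, and L.~Di Cerbo and Stover \cite{stover} classified
all examples of that volume. In dimension $n\geq3$, G.~and L.~Di Cerbo
\cite{dicerbo} proved that $K_Y+tD$ is ample for $0<t<1$. They remarked that an
explicit three--dimensional example seemed to be missing, and asked whether
$K_Y$ can fail to be ample (\cite{dicerbo}, Question 1.8). Bakker and Tsimerman
\cite{bakker} showed that it cannot if $n\geq6$. Theorem 1 answers the question
in the affirmative, so the range $0<t<1$ is optimal for $n=3$.

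The divisor $X$ itself is known: it belongs to Varley's fourfold with ten
vanishing thetanulls \cite{varley}. By Debarre \cite{debarre1} this is the
largest number possible on an indecomposable principally polarized abelian
fourfold. What is new is its uniformization. I build $X$ from a pencil of the
type studied by Barth \cite{barth}, by a construction found in
\cite{debarre2}, and eight of the ten surfaces come from a quaternion group of
automorphisms. The strategy of removing abelian subvarieties until the
Miyaoka--Yau inequality becomes an equality is Hirzebruch's. No computer
calculation is needed.

These results do not improve the bounds for the number of nodes of a surface
in $\PP_3$. I have not been able to decide whether Miyaoka's bound is
asymptotically sharp there. Also, (iii) says nothing about ball quotients which
have no smooth toroidal compactification.

\section*{The Quaternion Group}
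Let $E$ be the elliptic curve with affine equation $y^2=1-x^4$. The function
$x$ has two simple zeros, two simple poles, and the four nondegenerate critical
points $(i^k,0)$. The commuting automorphisms
\[
    \rho\colon(x,y)\longmapsto(ix,y),\qquad
    \varepsilon\colon(x,y)\longmapsto(x,-y)
\]
multiply the holomorphic form $dx/y$ by $i$ and $-1$. Hence
$\tau=\rho^2\varepsilon$ is a translation of order two, and
\[
    B=(E\times E)/\langle(\tau,\tau)\rangle
\]
is an abelian surface. The rational function $\varphi=x_1x_2$ descends to $B$,
where its level curves form a pencil without fixed components.

\begin{lemma}
The pencil has four base points, and near each of them $\varphi$ is the
quotient of two local coordinates. Outside the base points $\varphi$ has
exactly twelve critical points. They are nondegenerate, and two of them lie
over each of the values $0,\infty,\pm1,\pm i$.
\end{lemma}
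\pf We work on $E\times E$, where all numbers of points are doubled.
\begin{itemize}
\item The base points are the eight points with $(x_1,x_2)=(0,\infty)$ or
   $(\infty,0)$. There $\varphi$ has the stated form.
\item At the four points with $x_1=x_2=0$, $\varphi$ is the product of two
   local coordinates. So is $1/\varphi$ at the four points with
   $x_1=x_2=\infty$.
\item If exactly one $x_j$ lies in $\{0,\infty\}$, then $\varphi$ or
   $1/\varphi$ is a local coordinate times a unit, so the point is not critical.
\item Elsewhere $\log\varphi=\log x_1+\log x_2$. The critical points are the
   sixteen points with $y_1=y_2=0$. They are nondegenerate, and on them
   $\varphi$ takes each fourth root of unity four times.\done
\end{itemize}

Let $M$ be the line bundle of the pencil. Then $M^2=4$, so $M$ is ample of type
$(1,2)$ and $h^0(M)=2$. Thus the pencil is the complete linear system $|M|$,
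and $\varphi=s_0/s_1$ for a basis $s_0,s_1$ of $H^0(M)$. The translations of
$B$ preserving $M$ form a group $T\cong\Z_2^2$.

Now define two automorphisms of $E\times E$ by
\[
    a\colon(p_1,p_2)\longmapsto(\rho p_1,\rho^{-1}p_2),\qquad
    b\colon(p_1,p_2)\longmapsto(p_2,\varepsilon p_1).
\]
Both preserve $\varphi$ and commute with $(\tau,\tau)$. They satisfy
\[
    a^4=1,\qquad a^2=(\tau,\tau)\,b^2,\qquad ba=a^{-1}b,
\]
and their linear parts are
\[
    \begin{pmatrix}i&0\\0&-i\end{pmatrix},\qquad
    \begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
So on $B$ they generate a quaternion group $Q$ of order eight, which acts on
tangent vectors by its standard representation. In this representation the
only scalars are $\pm1$, no element except the identity has the eigenvalue $1$,
and there is no invariant quadratic form except zero.

\begin{lemma}
\begin{itemize}
\item[(a)] $Q$ is transitive on the base points, with stabilizers of order two.
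\item[(b)] $Q$ is transitive on the two critical points over any critical
   value, with stabilizers of order four.
\item[(c)] $T$ is simply transitive on the base points and commutes with $Q$.
\end{itemize}
\end{lemma}
\pf (a) The elements of $Q$ preserve every member of the pencil. One which
fixes a base point therefore preserves every tangent direction there, and its
linear part is a scalar. So the stabilizers have order at most two. As there
are only four base points, (a) follows.

(b) If $Q$ fixed a critical point, the Hessian of $\varphi$ or $1/\varphi$ at
that point would be an invariant quadratic form. So $Q$ interchanges the two
points.

(c) $T$ preserves $|M|$ and acts freely, so it is simply transitive on the base
points. By (a), both $T$ and $Q$ act on these points through a transitive Klein
four--group. The symmetric group $S_4$ has only one such subgroup, and it is
abelian. Hence for $q\in Q$ and $t\in T$ the translation $qtq^{-1}t^{-1}$ fixes
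the base points, and is trivial.\done

\section*{The Construction of $X$}
The pairs of points which lie on a common member of the pencil form the divisor
\[
    X'=\left\{(p,p')\mid s_0(p)\,s_1(p')=s_1(p)\,s_0(p')\right\}
    \subset B\times B .
\]
It belongs to the ample bundle $M\boxtimes M$, so $(X')^4=6\cdot4\cdot4=96$.
For every base point $\beta$ and every $q\in Q$ it contains the abelian surfaces
\[
    V_\beta=\{\beta\}\times B,\qquad H_\beta=B\times\{\beta\},\qquad
    G_q=\{(p,qp)\mid p\in B\}.
\]
Since $q^*M\cong M$, their degrees are
\[
    (X')^2\cdot V_\beta=(X')^2\cdot H_\beta=M^2=4,\qquad
    (X')^2\cdot G_q=(2M)^2=16 .
\]

Let $T$ act diagonally on $B\times B$. It permutes the members of the pencil
and so preserves $X'$. Put
\[
    A=(B\times B)/T,\qquad X=X'/T .
\]
Then $X$ is ample and $X^4=24=4!$, so $X$ is a theta divisor on $A$.

By Lemma 2(c), the four surfaces $V_\beta$ map isomorphically onto one abelian
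surface in $X$, and so do the four surfaces $H_\beta$. Each $G_q$ is
$T$--invariant, with image $G_q/T$. We obtain ten abelian surfaces
$D_1,\ldots,D_{10}\subset X$, each of degree four. Thus
\begin{equation}\label{numbers}
    X^4=24,\qquad \sum_{j=1}^{10}X^2\cdot D_j=40 .
\end{equation}
Their tangent planes are $0\times\C^2$, $\C^2\times0$ and the graphs of the
linear parts of the elements of $Q$. For $q\neq q'$ the linear part of
$q^{-1}q'$ does not have the eigenvalue $1$. So the ten planes are pairwise
complementary, and any two of the $D_j$ meet transversally in $A$.

\section*{$X$ has ten nodes}
\begin{lemma}
$X$ has ten nodes and no other singularities. Every node lies on exactly four
of the surfaces $D_j$.
\end{lemma}
\pf Let $(p,p')\in X'$. By Lemma 1 there are three cases.
\begin{itemize}
\item Both $p$ and $p'$ are base points. After trivializing $M$ locally, the
   functions $s_0(p),s_1(p),s_0(p'),s_1(p')$ are coordinates, so $X'$ has a
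   node. By Lemma 2(a) it lies on $V_p$, on $H_{p'}$ and on two of the $G_q$.
   There are $16$ such points.
\item Exactly one of them, say $p$, is a base point. Then $ds_0$ and $ds_1$ are
   independent at $p$, while $s_0$ and $s_1$ do not both vanish at $p'$. So
   $X'$ is smooth at $(p,p')$.
\item Neither is a base point. Then $X'$ is given locally by
   $\varphi(p)=\varphi(p')$, or by the same equation for $1/\varphi$. It is
   singular exactly if $p$ and $p'$ are both critical, and then it has a node.
   By Lemma 2(b) this node lies on four of the $G_q$. There are
   $6\cdot2\cdot2=24$ such points.
\end{itemize}
So $X'$ has $40$ nodes. Since $X'\to X$ is unramified of degree four, the lemma
follows.\done

The involution $(a^2,a^2)$ of $A$ has linear part $-1$, preserves $X$ and fixes
all ten nodes. So the nodes are vanishing thetanulls. As the singularities of
$X$ are isolated, $(A,X)$ is neither a product nor a hyperelliptic Jacobian. By
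\cite{debarre1} it is therefore Varley's fourfold. This identification is not
used below.

\section*{$X$ yields a ball quotient}
Let $Y$ be any smooth projective threefold, $K$ its canonical divisor, and
$D\subset Y$ a disjoint union of abelian surfaces. Write $N=K+D$ and
$\bar c_k=c_k(\Omega^1_Y(\log D))$. By adjunction $N$ is trivial on $D$, so
$N\cdot D=0$ in cohomology. The residue sequence gives
$\bar c_2=c_2(Y)+KD+D^2$. Moreover $T_Y|_D$ has the trivial subbundle $T_D$ of
rank two. Hence
\begin{equation}\label{chern}
    \bar c_1=N,\qquad \bar c_2=c_2(Y),\qquad N\cdot D=0,\qquad
    c_2(Y)\cdot D=0 .
\end{equation}

Let $\mathcal E=\Omega^1_Y(\log D)\oplus\cO_Y$, with the Higgs field
$\theta(\alpha,g)=(0,1)\otimes\alpha$. I use the following published results.
\begin{itemize}
\item[(A)] If $N$ is nef and big, then $\Omega^1_Y(\log D)$ is semistable with
   respect to $N$. That is, every subsheaf $F$ of rank $r$ satisfies
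   $c_1(F)\cdot N^2\leq\frac r3N^3$ (Guenancia and Taji \cite{guenancia}).
\item[(B)] If $(\mathcal E,\theta)$ is slope stable with respect to an ample
   divisor $L$, then
   \[
       (8\bar c_2-3\bar c_1^{\,2})\cdot L\geq0 .
   \]
   If equality holds, then $Y\setminus D=\Ball^3/\Gamma$ for a torsion free
   lattice $\Gamma$, and $Y$ is its toroidal compactification (Deng
   \cite{deng}, Theorem A; earlier criteria of this kind are due to Tian--Yau
   and Tsuji).
\item[(C)] If $(Y,D)$ is a smooth toroidal compactification, then
   $8\bar c_2=3\bar c_1^{\,2}$ (\cite{deng}, Theorem B), and its volume is
   $\pi^3N^3/6$ (\cite{dicerbo}, Section 4).
\end{itemize}

\begin{proposition}
Let $X$ be an ample divisor in an abelian fourfold $A$, with only nodes as
singularities. Let $D_1,\ldots,D_m\subset X$, $m\geq1$, be abelian surfaces.
Assume that any two of them are disjoint or meet transversally in $A$, and that
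every node lies on at least one of them. Then $X$ has a projective small
resolution $Y$ on which the $D_j$ lift to disjoint abelian surfaces, with union
$D$, and
\[
    3\sum_{j=1}^m X^2\cdot D_j\;\leq\;5\,X^4 .
\]
If equality holds, $(Y,D)$ is a smooth toroidal compactification with
$N^3=\frac83X^4$.
\end{proposition}
\pf Put $\kappa=X^4$ and $\delta=\sum X^2\cdot D_j$.

\medskip\noindent{\em The resolution.}
Blowing up a node replaces it by a smooth quadric. The tangent planes of the
$D_j$ through the node define lines on this quadric. These lines are disjoint
by transversality, so they belong to one ruling. Contract this ruling. Doing so
at every node gives a small resolution $\sigma\colon Y\to X$, at first as a
compact complex manifold.

The blow--up of $D_j$ at the nodes maps to $Y$, and its exceptional lines are
contracted. So the inclusion $D_j\to X$ lifts to an embedding $D_j\to Y$. If
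$D_j$ passes through a node, its lift meets the exceptional curve $\ell$ of
that node in a single point. Different surfaces give different points of
$\ell$. Two surfaces which meet transversally in $A$ cannot meet at a smooth
point of $X$. Hence the lifts are disjoint.

We have $D\cdot\ell>0$ for every exceptional curve, so $D$ is $\sigma$--ample.
Also $K=\sigma^*K_X$, and $K_X=X|_X$ is ample. Thus $K+tD$ is ample for small
$t>0$, and $Y$ is projective. The divisor $N$ has degree zero on curves in $D$,
and on all other curves both $K$ and $D$ have nonnegative degree. So $N$ is nef,
and
\[
    L_t=K+tD\quad\text{is ample for all rational }t\text{ with }0<t<1 .
\]

\medskip\noindent{\em The Chern numbers.}
Clearly $K^3=\kappa$ and $K^2\cdot D=\delta$. By (\ref{chern}),
\[
    N^3=N^2\cdot K=N\cdot K^2=\kappa+\delta ,
\]
so $N$ is big. A high multiple of $K$ is represented by a smooth surface $S$
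which misses the exceptional curves. On $S$ the normal sequence of $X$ in $A$
gives $c(T_Y|_S)=(1+K|_S)^{-1}$. Therefore $c_2(Y)\cdot K=\kappa$. Using
(\ref{chern}) again we find, for every $t$,
\begin{equation}\label{defect}
    (8\bar c_2-3\bar c_1^{\,2})\cdot L_t=8\kappa-3(\kappa+\delta)
    =5\kappa-3\delta .
\end{equation}

\medskip\noindent{\em Stability.}
Let $\mathcal E'\subset\mathcal E$ be a saturated Higgs subsheaf of rank one,
two or three. It has a nonzero local section $(\alpha,g)$. If $\alpha\neq0$,
contract $\theta(\alpha,g)$ with a suitable vector field. In either case
$\mathcal E'$ has a local section $(0,h)$ with $h\neq0$. Being saturated, it
contains $\cO_Y$. So $\mathcal E'=F\oplus\cO_Y$, where
$F\subset\Omega^1_Y(\log D)$ has rank $r\leq2$.

Choose a divisor $H$ such that the bundles $\Omega^r_Y(\log D)$, $r=0,1,2$,
embed into direct sums of copies of $\cO_Y(H)$. Then $H-c_1(F)$ is effective or
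zero. Since $K$ is nef, $c_1(F)\cdot K^2\leq C$, where $C=H\cdot K^2$ does not
depend on $F$.

From $N\cdot D=0$ we get $K^2=N^2+D^2$ and $L_t^2=N^2+(1-t)^2D^2$. With
$s=(1-t)^2$ this reads
\[
    L_t^2=(1-s)N^2+sK^2 .
\]
So the $L_t$--slope of $\mathcal E$ is $N^3/4$. By (A), the $L_t$--slope of
$\mathcal E'$ is at most
\[
    \frac{1}{r+1}\left((1-s)\,\frac r3\,N^3+sC\right).
\]
As $t\to1$ this tends to $0$, $N^3/6$ or $2N^3/9$, for $r=0,1,2$. All three
limits are less than $N^3/4$. Hence $(\mathcal E,\theta)$ is $L_t$--stable for
$t$ close to $1$.

\medskip\noindent{\em Uniformization.}
Now (B) and (\ref{defect}) give $3\delta\leq5\kappa$. If equality holds, then
$N^3=\frac83\kappa$, and $Y$ is the toroidal compactification of a quotient
$\Ball^3/\Gamma$ with $\Gamma$ torsion free. The stabilizer of a cusp is the
fundamental group of the unit normal bundle of some $D_j$, so it is nilpotent.
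If one of its elements had a rotational part $R\neq1$ in $U(2)$, then no power
of $R-1$ would vanish. The iterated commutators of that element with a suitable
Heisenberg translation in $\Gamma$ would then never be trivial. So all
parabolic elements of $\Gamma$ are unipotent.\done

\section*{The Volume of $Y$ is minimal}
\begin{lemma}
The volume of a smooth toroidal compactification $(Y,D)$ of dimension three is
$-\chi(\cO_Y)\cdot32\pi^3/3$.
\end{lemma}
\pf By (C), (\ref{chern}) and Riemann--Roch,
\[
    3N^3=8\,\bar c_2\cdot N=8\,c_2(Y)\cdot K=-8\cdot24\,\chi(\cO_Y).
\]
So $N^3=-64\,\chi(\cO_Y)$, and the formula for the volume in (C) applies.\done

\noindent{\bf Proof of Theorem 1:}\
The divisor $X$ and the surfaces $D_1,\ldots,D_{10}$ constructed above satisfy
the assumptions of Proposition 1, by Lemma 3. By (\ref{numbers}) both sides of
its inequality equal $120$. So $(Y,D)$ is a smooth toroidal compactification
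with ten cusps and $N^3=64$, and its volume is $32\pi^3/3$.

A smooth divisor of this class would have Euler number $-X^4=-24$. Each node
adds one, and its small resolution adds one more. Hence
\[
    e(Y\setminus D)=e(Y)=-24+2\cdot10=-4 .
\]
This proves (i). It also provides a check, since proportionality with $\PP_3$
requires $e=-N^3/16$.

The divisor $K_Y$ is the pull--back of the ample divisor $K_X$. So $X$ is the
canonical model, and $K_Y$ has degree zero on the ten exceptional curves.
Contracting these rational curves does not change the fundamental group. As
$A\setminus X$ is smooth and affine, the Lefschetz theorem gives
$\pi_1(Y)=\pi_1(X)=\pi_1(A)=\Z^8$. This proves (ii).

By Lemma 4 every volume in (iii) is a positive integer multiple of
$32\pi^3/3$. Conversely, choose an isogeny $A_k\to A$ of degree $k$. The
preimage of $X$ and the components of the preimages of the $D_j$ again satisfy
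the assumptions of Proposition 1, and both sides of the inequality equal
$120\,k$. We obtain a smooth toroidal compactification of volume
$32\pi^3k/3$. Its canonical model has $10k$ nodes, so its canonical divisor is
not ample.\done

\end{document}
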